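# Resolution of singularities when the characteristic is large compared with the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a variety over a perfect field of characteristic $p$ has a resolution of singularities as soon as $p$ exceeds an explicit constant depending only on its dimension. Degrees and multiplicities are unrestricted. The proof gives principalization and embedded resolution by canonical weighted blow-ups.

## 1. Introduction

Put $p(d)=(600d)^{6d}$. Varieties are integral and separated.

**Theorem 1.** *Let $X$ be a variety over a perfect field of characteristic $p>p(\dim X+1)$. Then there is a proper birational morphism from a smooth variety onto $X$.*

**Theorem 2.** *Let $W$ be a smooth variety of dimension at most $d$ over a perfect field of characteristic $p>p(d)$.*

1. *Every nonzero ideal on $W$ becomes invertible after finitely many stack-theoretic weighted blow-ups, with centres lying over its zero locus.*
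2. *The strict transform of a closed subvariety $X\subsetneq W$ becomes smooth after finitely many weighted blow-ups, with centres lying over $\operatorname{Sing}X$.*
3. *Such an $X$ has a projective resolution by a smooth variety which is an isomorphism over the smooth locus of $X$.*

*The sequences in (1) and (2) commute with smooth surjections between ambient varieties of dimension at most $d$.*

We do not treat the remaining small primes. We also make no normal crossings assertion about the exceptional divisor.

### Previous results

Resolution is due to Hironaka in characteristic zero [Hi]. In characteristic $p$ it is known up to dimension three, by Abhyankar [Ab] for $p>5$ and by Cossart–Piltant [CP] for all $p$.

In higher dimension it was known when $p$ is large in terms of the *degrees of the equations* (Eklof [Ek], Bierstone–Grigoriev–Milman–Włodarczyk [BGMW]). For a fixed $p$ this covers only a bounded family in each ambient dimension. There are also de Jong's alterations [dJ], Temkin's inseparable local uniformization [Te], and results for special classes such as [MN]. More general programmes have been announced, for example [Hu, Ti]; we do not use them. To my knowledge, even local uniformization of fourfolds had not been established in any one positive characteristic.

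The shape of our algorithm is that of Abramovich–Temkin–Włodarczyk [ATW] and McQuillan [McQ] in characteristic zero; see also [Wl]. In characteristic $p$ such an algorithm was known for plane curves [AQS].

### The idea

Benito, Bravo and Encinas [BBE] express a basic resolution invariant in characteristic $p$ through the Samuel slope, which is an extremum over coordinate systems. We also optimize over coordinates, but we optimize all the weights at once. The invariant of [ATW] minimizes the weights of an admissible centre *lexicographically*. We minimize a *norm*, roughly $\sum c_iw_i$, where
$$c_1\gg c_2\gg\dots\gg c_n\gg c_1/p .$$

For example, for $z^p+ty^p$ the lexicographic choice is $(\frac1p,\frac1{p+1},\frac1{p+1})$, and it reproduces the singularity. The norm prefers $(\frac1p,\frac1p,0)$, which resolves it.

In general inseparability causes errors of relative size $1/p$, as in Moh's bound [Mo]. Such errors can accumulate [HP]. The main point of this paper, Proposition 4.2, is that each error comes with a gain that outweighs it.

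The proof borrows ideas from Kempf's instability theory [Ke], Kiselman's minimum principle [Ki], Langton's method [La], and extension over punctured regular surfaces as in [AHH].

## 2. The invariant

Fix $n$. Until the last section, $k$ is an uncountable algebraically closed field of characteristic $p>(200n)^{2n}$, and $(R,\mathfrak m)$ is a power series ring over $k$ in at most $n$ variables.

Put $\tau=1/(10n)$. Choose $\mathbb Q$-linearly independent positive reals
$$c_1>b_1>c_2>b_2>\dots>c_n>b_n$$
with consecutive ratios between $100n$ and $200n$. Then
$$10nc_1/p\le c_n/4. \tag{2.1}$$
For a vector $w\ge0$, sorted decreasingly and padded with zeros, define
$$\|w\|=\sum_i\Big(c_iw_i+b_i\max\{w_i,(1+\tau)w_{i+1}\}\Big)=\max_T\,\langle c^T,w\rangle .$$
Here $T\subset\{1,\dots,n\}$ records the indices at which the second entry of the maximum is used. The terms $b_i$ are needed in Lemma 3.2. We have $\sum_l c^T_l\le2c_1$ and
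$$c_i^T\ge c_i,\qquad \sum_{l>i}c_l^T\le 2b_i\le \frac{c_i}{50},\qquad \sum_{l>i}c^T_l\le 2c_{i+1}\ \text{ if } i\notin T. \tag{2.2}$$
Each $c^T$ is decreasing, so $\|\cdot\|$ is convex and monotone. Two rational vectors with the same norm agree up to order.

A *chart* is a coordinate system $x$ of $R$ with real weights $w\ge0$. We identify it with its monomial valuation $v=v_{x,w}$.

If $v\ge v'$ and the two charts have the same weights, then $v=v'$. Indeed, the primes $\{v>0\}\supset\{v'>0\}$ have the same height, so they coincide. The primary ideals $\{v\ge a\}\supset\{v'\ge a\}$ then have the same colength at this prime.

A chart is *admissible* for an ideal $I$ if $v(I)\ge1$. Define
$$\mu(I)=\inf\{\|w\| : (x,w)\text{ is admissible for }I\},\qquad \mu(R)=\infty .$$
An admissible chart attaining the infimum is *optimal*. Worse singularities have smaller $\mu$, and $I\subset I'$ implies $\mu(I)\le\mu(I')$.

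**Lemma 2.1.** *Let $I\subset\mathfrak m$.*

(a) *For fixed coordinates there is a unique admissible $w$ of least norm, and it is rational.*

(b) *An optimal chart exists.*

(c) *The set of all values of $\mu$ contains no infinite strictly increasing sequence.*

(d) *$\mu(I)\le\mu(I+\mathfrak m^\nu)\le\mu(I)+2c_1/\nu$.*

(e) *Restriction to a smooth hypersurface does not increase $\mu$. Adjoining variables does not change $\mu$.*

*Proof.* (a) The admissible weights form a rational polyhedron. Subdivide it into rational cells on which the norm is linear and the order of the weights is fixed. In each cell the minimizers, if any, form a bounded face. This face is a point, because distinct rational points of a cell have distinct norms. So the convex set of minimizers is a single rational point.

(b) Take a minimizing sequence whose weights converge to $w$. For each $\nu$, consider the coordinate systems modulo $\mathfrak m^\nu$ with $I\subset\{v_{x,w}\ge1\}+\mathfrak m^\nu$. They form a nonempty algebraic set. A countable inverse system of nonempty algebraic sets over the uncountable field $k$ has nonempty limit.

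(c) The value $\mu(I)$ is the minimum in (a) for the ideal $D$ generated by the monomials occurring in $I$ in optimal coordinates. Every infinite sequence of monomial ideals has a pair $D_i\supset D_j$ with $i<j$ [Mac].

(d) Add $1/\nu$ to every weight.

(e) Sort the weights of a chart, and let $x_i$ be the last coordinate occurring linearly in the equation of the hypersurface. Give the other coordinates the weights $\max(w_l,w_i/2)$. On the hypersurface $x_i$ then has value at least $w_i$, so admissibility is preserved.

Let $g$ be the last index with $w_g\ge w_i/2$. In the sorted weight vector, the first $g$ entries do not increase, and their sum drops by at least $w_i/2$. Each later entry increases by at most $w_i/2$. By (2.2) the norm does not increase. The second assertion follows from the first. ∎

For $I+\mathfrak m^\nu$ only finitely many weight vectors arise in (a). So by Chevalley's theorem $\mu(I+\mathfrak m^\nu)$ is constructible in families. By (d), $\mu$ is unchanged by extension of the algebraically closed ground field.

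## 3. Semistability

In §§3–6 we fix a nonzero sorted rational vector $w$ and put $\mu=\|w\|$. Group the variables into blocks $Y_1,\dots,Y_r$ of weights $\omega_1>\dots>\omega_r>0$, and variables $u$ of weight $0$. *Degree* means $w$-degree.

Let $\mathcal T=\{T:\langle c^T,w\rangle=\mu\}$. Let $\delta$ be a real weight vector which is nonnegative on $u$. Write $\delta^\natural$ for the result of sorting it within each block and within $u$, and put
$$\|\delta\|_w=\max_{T\in\mathcal T}\langle c^T,\delta^\natural\rangle .$$
Then $\|w+\epsilon\delta\|=\mu+\epsilon\|\delta\|_w$ for small $\epsilon>0$.

The value of a finite set under a valuation is the least value of its elements. A finite set $J_1\subset k[[u]][Y]$ of homogeneous elements of degree one is *semistable* if
$$\mu\, v_{y,\delta}(J_1)\le\|\delta\|_w$$
for every homogeneous coordinate system $y$ of $k[[u]][Y]$ and every such $\delta$.

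An admissible chart $v$ is *locally optimal* if its weights have least norm among the admissible weights, in every coordinate system in which $v$ is monomial. Optimal charts are locally optimal.

**Lemma 3.1.** *An admissible chart with weights $w$ is locally optimal for $I$ if and only if the degree one parts $J_1$ of a set of generators of $I$ are semistable.*

*Proof.* Up to taking initial forms, the coordinate systems in the two definitions are the same. For small $\epsilon$, the weights $w+\epsilon\delta$ give $I$ the value $1+\epsilon v_{y,\delta}(J_1)$. (If $J_1=0$, both conditions fail.) So a destabilizing $\delta$ improves $w$ after rescaling. Conversely, if $w'$ improves $w$, then $\delta=w'-w$ destabilizes. ∎

Let $Q$ be a $k$-point of $\{u=0\}$. Call a chart at $Q$ *block-linear* if its coordinates are coordinates of $k[[u]]$ together with vectors $A_j(Y_j-\phi_j)$. Here the invertible matrix $A_j$ and the vector $\phi_j$ are power series at $Q$ in $u,Y_{j+1},\dots,Y_r$.

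**Lemma 3.2.** *Let $v'$ be a chart at $Q$ with sorted weights $w'$. There is a block-linear chart $v''\ge v'$ whose weights $\delta$ satisfy $\|\delta\|_w\le\|w'\|$. It can be chosen so that equality implies $v''=v'$ and $\delta^\natural=w'$.*

*Proof.* Suppose first that some $l$ has $w_l=w_{l+1}>0$ and $w'_l>(1+2\tau)w'_{l+1}$. Take the first such $l$, and raise all later weights to $\omega=w'_l/(1+2\tau)$. Call the result $w''$. Every $T\in\mathcal T$ contains $l$, so
$$\langle c^T,w''\rangle=\langle c^{T\setminus\{l\}},w''\rangle-b_l\tau\omega\le\|w'\|+(2c_{l+1}-b_l\tau)\omega<\|w'\|.$$
Since $(1+2\tau)^n<4/3$, we may now assume the following: in the positions of each block, the least weight is at least $3/4$ of the greatest.

Let $Y_1$ have $m$ variables, and let $R_1$ be the power series ring in the other variables. Run through the coordinates of $v'$ in order of decreasing weight. Select a coordinate when its differential along $Y_1$ is independent of those already selected. This selects $y_1,\dots,y_m$, with weights $a_i\le w_i'$.

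Call the other coordinates $x_1,x_2,\dots$. Subtract from each $x_l$ a constant combination of the $y_i$ preceding it, so that its differential along $Y_1$ vanishes. This does not change $v'$. Now $x_l\in x_l^0+\mathfrak m\cdot(y)$, where $x^0$ is a coordinate system of $R_1$.

Put
$$a_i^+=\max(a_i,w_1'/2)\le w'_i,\qquad \gamma=\sum_{i\le m}(w_i'-a_i^+).$$
Give $y_i$ the weight $a_i^+$ and $x^0_l$ the weight $w'_{m+l}+4\gamma$. We check that the value of $x_l$ has not decreased.

This is clear if $x_l$ comes after $y_m$. Otherwise let $g\le m$ be the first unselected position. The old weight of $x_l$ is at most $w'_g$, and $w'_{m+l}\ge a_m$. Since $a_i^+\le w'_{i+1}$ for $g\le i<m$, we have $\gamma\ge w'_g-a_m^+$. Hence $\mathfrak m\cdot(y)$ has value at least $a_m^++\min(w_1'/2,4\gamma)\ge w_g'$. Also $x_l^0$ has weight at least $a_m+4\gamma\ge w'_g$. The last inequality is clear if $a_m=a_m^+$, and otherwise $\gamma\ge w_1'/4$.

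So the new chart dominates $v'$. Write the ideal $(y)$ as $(Y_1-\phi_1)$ with $\phi_1$ over $R_1$. Since $(y)^2$ has value at least $w_1'$, we may replace $y$ by its linear part $A_1(Y_1-\phi_1)$.

By (2.2), each $\langle c^T,\cdot\rangle$ has decreased strictly unless $\gamma=0$. If $\gamma=0$ the weights are unchanged. Now repeat the step for $Y_2$ in $R_1$, and so on. ∎

## 4. A minimum principle

We now allow coordinates with denominators. Valuations are real valued and trivial on $k$. A *good field* is the perfect closure of a discretely valued field containing $k$.

### Norms

A *norm* on a finite-dimensional vector space over $(L,v)$ is a function
$$N\Big(\sum a_ie_i\Big)=\min\big(v(a_i)+N(e_i)\big)$$
for some basis $e$, called *orthogonal*. If all $N(e_i)=0$, the basis is *orthonormal* and $N$ is a *lattice norm*.

We use the following standard facts [Pa]. Every flag has an adapted orthogonal basis. Two norms $N,N'$ have a common orthogonal basis. Their values on it define distances $\operatorname{dist}$ (Euclidean) and $\operatorname{dist}_\infty$, and a segment $N_t$ from $N$ to $N'$. Finally, the Bruhat–Tits inequality holds:
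$$\operatorname{dist}(N_t,N'')^2\le(1-t)\operatorname{dist}(N,N'')^2+t\operatorname{dist}(N',N'')^2-t(1-t)\operatorname{dist}(N,N')^2. \tag{4.1}$$

We also use that reflexive modules over a two-dimensional regular local ring are free. Thus arbitrary lattices at finitely many height one primes, together with the standard lattices at all the others, have a common basis. We call this a *Hartogs basis*.

### Towers

Put $\eta=c_n\omega_r/(10\mu)$. Let $C\supset k$ be a field, and let $J\subset C[u,Y]$ be a finite set of polynomials of degree at most $1+\eta$. In this section the number of variables $u$ is arbitrary. Put $L_j=C(u,Y_{j+1},\dots,Y_r)$.

When discussing one block $Y_j=(Z_1,\dots,Z_m)$, we write $c^T_{(1)},\dots,c^T_{(m)}$ for the entries of $c^T$ in its positions. We put $\kappa=c_i/4$, where $i$ is its last position. Let $E$ be the $L_j$-space with basis $1,Z_1,\dots,Z_m$. The *standard norm* $N_{\rm st}$ makes this basis orthonormal.

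Let $v$ be a valuation of $L_j$, and let $N$ be a norm on $E$ with orthogonal basis $e_0,\dots,e_m$. Let $v_N$ be the Gauss extension of $v$ to $L_{j-1}$ in the variables $e_i/e_0$, with weights $N(e_i)-N(e_0)$. It depends only on $N$.

There is an orthogonal basis $1,y_1,\dots,y_m$ whose linear parts form a matrix in $GL_m(\mathcal O_v)$. The numbers $a_i=v_N(y_i)$, sorted decreasingly, are the *weights* of $N$. Define $\operatorname{cost}(N)\in\mathbb R^{\mathcal T}$ by $\operatorname{cost}(N)_T=\sum c^T_{(i)}a_i$. For $0\le s\le m$ put
$$P_s(N)=\min_{i_1,\dots,i_s} N(1\wedge Z_{i_1}\wedge\dots\wedge Z_{i_s})=(s+1)N(1)+a_{m-s+1}+\dots+a_m .$$
Summation by parts gives
$$\operatorname{cost}(N)_T=c^T_{(1)}P_m-\sum_{s=1}^{m-1}\big(c^T_{(m-s)}-c^T_{(m-s+1)}\big)P_s-\Big(c^T_{(m)}+\sum_ic^T_{(i)}\Big)P_0. \tag{4.2}$$

For $z\in\mathbb R^{\mathcal T}$ define functions $\Phi_j$ on valuations of $L_j$, with values in $\mathbb R\cup\{+\infty\}$, by
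$$\Phi_0(v,z)=\mu v(J)-\max_Tz_T,$$
$$G(N,z)=\Phi_{j-1}(v_N,z+\operatorname{cost}N),\qquad \Phi_j(v,z)=\sup_NG(N,z).$$
Thus $\Phi_j$ is a supremum over *towers* of $j$ norms. It has three elementary properties.

**(E1)** $\Phi_j$ is positively homogeneous in $(v,z)$ and nonincreasing in $z$. Adding $t$ to all entries of $z$ subtracts $t$ from $\Phi_j$.

**(E2)** Fix the orthogonal bases of a tower. Its value is then a continuous function of $z$, of the values of the basis vectors, and of the $v$-values of finitely many elements of $L_j$. Consequently:

- Strict lower bounds for $\Phi_j$ survive small perturbations.
- Lattice norms suffice when the value group is dense.
- Extending the constants $C$, and $v$ with them, does not decrease $\Phi_j$.
- $\Phi_j$ is unchanged if we adjoin a *generic constant*, that is, take the Gauss extension in a new variable and its $p$-power roots.

For the last point, specialize the highest root occurring in a tower to a general element of $k$.

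**(E3)** Put $M_T=\sum_ic^T_{(i)}+c^T_{(m)}/2$. Let $v$ be a valuation of $L_{j-1}$ which is nonnegative on $u$ and on the coefficients of $J$. If $a\ge0$ and $v(Y_l)\ge-a\omega_l/\omega_j$ for $l\ge j$, then
$$\Phi_{j-1}(v,-aM)\ge0 .$$
To see this, give $Y_l$ the weight $-a\omega_l/\omega_j$ for $l<j$. Then $\mu v(J)\ge-a(\mu+\mu\eta)/\omega_j$. Now use $\mu=\langle c^T,w\rangle$, (2.2), and $\mu\eta/\omega_j\le c_n/10$.

### Simultaneous approximation

The following Gram–Schmidt procedure will be used twice.

**Lemma 4.1.** *Let $\mathcal N$ be a set of norms on $E$ of $\operatorname{dist}_\infty$-diameter at most $\delta$. Fix $N\in\mathcal N$ and $\beta\ge0$. Construct a norm $N^\flat$ with orthogonal basis $y_0=1,y_1,\dots,y_m$ as follows.*

*Put $N^\flat(1)=N(1)$. Suppose that $N^\flat$ is within $\epsilon$ of every member of $\mathcal N$ on the span of $y_0,\dots,y_{s-1}$. For $N'\in\mathcal N$, choose $y^{N'}=Z_s+\sum_{l<s}\psi_l^{N'}y_l$ that is $N'$-orthogonal to this span. Put $\rho=N(y^N)-2\delta-\epsilon$. Then*
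$$v(\psi_l^{N'}-\psi_l^N)\ge\rho-N^\flat(y_l). \tag{4.3}$$
*Choose any $\psi_l$ with $v(\psi_l-\psi_l^N)\ge\rho-\beta-N^\flat(y_l)$. Put $y_s=Z_s+\sum\psi_ly_l$ and $N^\flat(y_s)=\rho-\beta$.*

*The resulting norm is within $m\beta+(3m+1)\delta$ of every member of $\mathcal N$.*

*Proof.* The number $N'(y^{N'})$ is the maximum of $N'$ on a fixed affine subspace, so it is within $\delta$ of $N(y^N)$. Hence $N(y^{N'}-y^N)\ge N(y^N)-2\delta$, which gives (4.3). It follows that each $y^{N'}$ is $N^\flat$-orthogonal to the span, with value $\rho-\beta$. So the error grows by at most $\beta+3\delta$ at each step. ∎

### The main inequalities

Let $A_0$ be a two-dimensional regular local $k$-algebra, and let $v_0$ be a discrete valuation dominating it. Let $A$ be the perfection of $A_0$, and $C$ the fraction field of $A$. For a height one prime $\mathfrak p=(f_\mathfrak p)$ of $A_0$, put $v_\mathfrak p=v_0(f_\mathfrak p)\operatorname{ord}_\mathfrak p$. Unique factorization gives $v_0=\sum_\mathfrak p v_\mathfrak p$ on $C^\times$.

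Write $A(\xi)$ for the localization of $A[\xi]$ at $\mathfrak m_AA[\xi]$. For a finite set $S$ of primes, let $A(\xi)_S$ be obtained by inverting the $f_\mathfrak p$ with $\mathfrak p\in S$.

A *family for $L_j$* is a presentation $L_j=C(\xi)$, with $\xi$ algebraically independent, such that $u,Y_{j+1},\dots,Y_r$ and the coefficients of $J$ lie in $A(\xi)_S$. We extend $v_0$ and the $v_\mathfrak p$ to $L_j$ as Gauss valuations in $\xi$, with weights zero.

**Proposition 4.2.** *The following hold for all $j$.*

**(A$_j$)** *For every family and all $z_\mathfrak p\in\mathbb R^{\mathcal T}$,*
$$\sum_{\mathfrak p\in S}\Phi_j(v_\mathfrak p,z_\mathfrak p)\le\Phi_j\Big(v_0,\sum z_\mathfrak p\Big).$$

**(B$_j$)** *Let $C$ be any good field, and $v$ the Gauss valuation of a presentation $L_j=C(\xi)$. Let $C'$ be obtained by adjoining generic constants $\xi^\circ$, and let $\alpha\in C'$ have value $\gamma\ge0$. Let $v'$ be the Gauss valuation of $C'(\xi)$ in $\zeta=(\xi-\xi^\circ)/\alpha$. Then*
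$$\Phi_j(v',z)\le\Phi_j(v,z)+10c_1n_j\gamma/p,$$
*where $n_j$ is the number of variables in $Y_1,\dots,Y_j$.*

**(C$_j$)** *For $j\ge1$, take a family and a basis $e$ of $E$ with matrix in $GL_{m+1}(A(\xi)_S)$. Let $N_0,N_\mathfrak p$ be the norms over $v_0,v_\mathfrak p$ making $e$ orthonormal. Then $\Delta_s=P_s(N_0)-\sum_{\mathfrak p\in S}P_s(N_\mathfrak p)$ is nonnegative, and*
$$G\Big(N_0,\sum z_\mathfrak p\Big)\ge\sum_{\mathfrak p\in S}G(N_\mathfrak p,z_\mathfrak p)+\kappa\sum_s\Delta_s .$$

*Proof.* Every $g\in A(\xi)_S$ satisfies $v_0(g)\ge\sum_{S}v_\mathfrak p(g)$, with equality for units. This proves (A$_0$). It also gives $\Delta_s\ge0$ and $\Delta_m=0$. Statement (B$_0$) holds because $v'$ extends $v$. Now assume (A$_{j-1}$) and (B$_{j-1}$).

*Step 1: proof of* (C$_j$). Write $1=\sum a_le_l$. Multiplying $e$ by a product of powers of the $f_\mathfrak p$, we may assume that the vector $a$ has $v_\mathfrak p(a)=0$ for every $\mathfrak p$. Then $a_l\in A(\xi)$ and $v_0(a)=\Delta_0$.

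Put $\chi_l=e_l/e_0$ and $\ell=a_0+\sum_{l\ge1} a_l\chi_l$. Then $\ell Z_i\in A(\xi)_S[\chi]$. The valuations $v_{N_0}$ and $v_{N_\mathfrak p}$ are Gauss valuations in $(\xi,\chi)$. This is not yet a family for $L_{j-1}$, because of the denominator $\ell$.

Adjoin new constants $\xi^\circ,\chi^\circ$, and let $A'$ be the perfection of $A_0(\xi^\circ,\chi^\circ)$. Put $\alpha=\ell(\xi^\circ,\chi^\circ)\in A'$. Then $v_0(\alpha)=\Delta_0$, and $\alpha$ is a unit at every prime coming from $A_0$. Substitute
$$(\xi,\chi)=(\xi^\circ,\chi^\circ)+\alpha\zeta .$$
This maps $A(\xi,\chi)$ into $A'(\zeta)$. Also $\ell/\alpha$ is a unit of $A'(\zeta)$, being a quotient of two polynomials in $A'[\zeta]$ with unit constant terms. So $\zeta$ is a family for $L_{j-1}$, with $S$ enlarged by the primes $\mathfrak q$ dividing $\alpha$.

At $\mathfrak p\in S$ the new valuation extends $v_{N_\mathfrak p}$. At $\mathfrak q$, the variables of $L_j$ and the coefficients of $J$ are integral, and $v_\mathfrak q(Z_i)\ge-v_\mathfrak q(\alpha)$. So (E3) gives $\Phi_{j-1}(v_\mathfrak q,-v_\mathfrak q(\alpha)M)\ge0$. Note that $\sum_\mathfrak qv_\mathfrak q(\alpha)=\Delta_0$.

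Apply (A$_{j-1}$) to the new family, and then (B$_{j-1}$) with $\gamma=\Delta_0$. Using (2.1), we get
$$\sum_SG(N_\mathfrak p,z_\mathfrak p)\le\Phi_{j-1}\Big(v_{N_0},\ \sum_S(z_\mathfrak p+\operatorname{cost}N_\mathfrak p)-\Delta_0M\Big)+\kappa\Delta_0 .$$
By (4.2) and (2.2),
$$\sum_S\operatorname{cost}N_\mathfrak p-\Delta_0M\ \ge\ \operatorname{cost}N_0+2\kappa\sum_s\Delta_s$$
in every entry. Now (E1) gives (C$_j$).

*Step 2: proof of* (A$_j$). Choose any lattice norms $N_\mathfrak p$ for $\mathfrak p\in S$. They are defined over the two-dimensional regular local ring $A_0^{1/q}(\xi)$, for some power $q$ of $p$. Apply (C$_j$) to a Hartogs basis and take suprema.

*Step 3: concavity.* Let $v$ be a Gauss valuation of $L_j=C(\xi)$ over a good field, and fix $z$. For lattice norms $N,N'$ and $t\in\mathbb Z[1/p]\cap(0,1)$, we claim that
$$G(N_t)\ge(1-t)G(N)+tG(N')+\kappa\big(N_t(1)-(1-t)N(1)-tN'(1)\big). \tag{4.4}$$
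The last term is nonnegative.

Let $O$ be the discrete valuation ring underlying $C$, with uniformizer $\pi$. Take for $A_0$ the local ring of $O[a,a']/(aa'-\pi)$ at $(a,a')$. Let $v_0$ be the Gauss extension with $v_0(a')=tv(\pi)$.

Let $e$ be orthonormal for $N$ and orthogonal for $N'$, with $N'(e_i)=\nu_iv(\pi)$. Apply (C$_j$) to the basis $e_i/a'^{\nu_i}$, with $S=\{(a),(a')\}$. Up to adjoining a generic constant, the three norms are $(1-t)N$, $tN'$ and $N_t$. This proves (4.4).

By (E3) we have $G(N)\ge-\text{const}-10c_1\operatorname{dist}_\infty(N,N_{\rm st})$. Prolong the segment from $N$ to $N'$ indefinitely and use concavity. This gives
$$G(N')\ge G(N)-10c_1\operatorname{dist}_\infty(N,N'). \tag{4.5}$$
In particular $G$ is either finite everywhere or identically $+\infty$.

In the finite case, for $\epsilon>0$ put
$$H(N)=G(N)-\epsilon\operatorname{dist}(N,N_{\rm st})^2 .$$
This is bounded above. By (4.1) and (4.4),
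$$\{H\ge\sup H-\lambda\}\ \text{ has diameter }O(\sqrt{\lambda/\epsilon}). \tag{4.6}$$

*Step 4: proof of* (B$_j$). We may take $\alpha\in C$. Consider the automorphisms $\sigma$ of $C'(\xi)$ which fix $L_j$ and translate $\zeta$ by vectors over $k$. They preserve $v'$, and hence the functions $G$ and $H$ over $v'$.

*Claim. Let $\psi\in C'(\xi)$ satisfy $v'(\sigma\psi-\psi)\ge\rho$ for all $\sigma$. Then some $\psi_0\in L_j$ satisfies $v'(\psi-\psi_0)\ge\rho-\gamma/p$.*

For a suitable power $q$ of $p$, work in the field
$$C(\xi^{\circ1/q},\xi^{1/q})=F(\zeta^{1/q}),\qquad F=C(\xi^{1/q}).$$
Its valuation is the Gauss extension of that of $F$. The hypothesis holds for a general translation, so $v'(\psi(\zeta')-\psi(\zeta))\ge\rho$ for independent variables $\zeta'$. Specializing $\zeta'$ to a general $k$-point gives $\phi\in F$ with $v'(\psi-\phi)\ge\rho$.

Let $D$ be a Hasse derivative of order $p^l<q$ with respect to one $\xi_i^{1/q}$, with $\xi^\circ$ held constant. It kills $\psi$. It equals $\alpha^{-p^l/q}$ times the corresponding derivative in $\zeta_i^{1/q}$, so it lowers values by at most $\gamma/p$. Thus $v(D\phi)\ge\rho-\gamma/p$.

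Expand $\phi=\sum\phi_\nu\xi^{\nu/q}$, with $0\le\nu_i<q$ and $\phi_\nu\in L_j$. These monomials are orthonormal. For each $\nu\ne0$, some $\binom{\nu_i}{p^l}$ is nonzero modulo $p$. Hence $v(\phi_\nu)\ge\rho-\gamma/p$ for $\nu\neq0$, and $\psi_0=\phi_0$ proves the claim.

Suppose $G$ is finite over $v'$, and let $\delta>0$ lie in the value group. By (4.6), there is a lattice norm $N$ with $G(N)\ge\Phi_j(v')-\delta$ whose orbit $\mathcal N$ under the $\sigma$ has diameter at most $\delta$.

Apply Lemma 4.1 with $y^{\sigma N}=\sigma y^N$ and $\beta=\gamma/p$. By (4.3) and the claim, every $\psi_l$ can be chosen in $L_j$. So $N^\flat$ is a lattice norm defined over $L_j$, and (4.5) gives
$$G(N^\flat\text{ over }v')\ge\Phi_j(v')-10c_1m\gamma/p-O(\delta).$$
If $G\equiv+\infty$, the same holds with $N^\flat=N_{\rm st}$.

Over $v$, the norm $N^\flat$ defines a Gauss valuation in some variables $(\xi,\chi)$. Apply (B$_{j-1}$) to it, with the same $\alpha$. The resulting valuation extends $v'_{N^\flat}$. Therefore
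$$G(N^\flat\text{ over }v')\le G(N^\flat\text{ over }v)+10c_1n_{j-1}\gamma/p.$$
Letting $\delta\to0$ proves (B$_j$). ∎

## 5. Removing denominators

From now on $C$ is the perfect closure of $k(\pi)$, with $v(\pi)=1$. We allow one extra variable $u_0$ of degree zero, which is ignored in $\|\cdot\|_w$.

Let $\theta$ be a vector of weights on $u_0,u$ and on some of the lowest blocks. Write $v_\theta$ for the monomial valuation over $C$. Write $z(\theta)_T$ for the part of $\langle c^T,\theta^\natural\rangle$ contributed by these variables, omitting $u_0$.

**Proposition 5.1.** *Let $J\subset k[u_0,u,Y]$ have degree at most $1+\eta$. Suppose its elements are homogeneous for an auxiliary $\mathbb Z$-grading of the variables that is constant on each block. Suppose $\Phi_r(v_\theta,z(\theta))>0$ for some positive weights $\theta$ on $u_0,u$.*

*Then there are coordinates $y_j=A_jY_j+\phi_j$ and weights $\delta$, positive on $u_0,u$, such that*
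$$\mu v_{y,\delta}(J)>\|\delta\|_w .$$
*Here $A_j$ and $\phi_j$ have entries in $k[u_0,u,Y_{j+1},\dots,Y_r]$, $\det A_j\in k^\times$, and the coordinates are homogeneous for the auxiliary grading.*

*Proof.* We descend on $j$. Suppose we have found coordinates $h=(u_0,u,y_r,\dots,y_{j+1})$ and weights $\theta$ with $\Phi_j(v_\theta,z(\theta))>0$. By (E2) we may take $\theta$ with entries in $\mathbb Z[1/p]$. We must find $y_j$.

*Step 1: increasing one weight.* Let $N$ be a lattice norm over $v_\theta$. Fix an index $i$ and $0<\lambda\in\mathbb Z[1/p]$. Put $\xi_l=h_l/\pi^{\theta_l}$. For $q$ a large power of $p$, let $B$ be the local ring of $k[\pi^{1/q},\xi]$ at $(\pi^{1/q},\xi_i)$.

Take a Hartogs basis $e$ which is orthonormal for $N$ and has matrix in $GL_{m+1}(B[1/\pi])$. Increase $\theta_i$ by $\lambda$, and let $N^+$ be the norm over the new valuation making $e$ orthonormal. With $\Delta_s=P_s(N^+)-P_s(N)\ge0$, we have
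$$G(N^+,z)\ge G(N,z)+\kappa\sum\Delta_s,\qquad \operatorname{dist}(N^+,N_{\rm st})\le\operatorname{dist}(N,N_{\rm st}). \tag{5.1}$$

For the first inequality, apply (C$_j$) to $A_0=k[\pi,\varpi]_{(\pi,\varpi)}$ with weights $(1,\lambda)$. Use the family $\xi$ with $\xi_i$ replaced by $\xi_i/\varpi$. At the prime $(\varpi)$ the norm is standard, and its contribution with $z=0$ is nonnegative by (E3).

For the second, the values of the minors of the matrix of $e$ do not decrease, and that of its determinant is unchanged. So the new elementary divisors are majorized by the old ones.

*Step 2: choosing the weights.* Let $\mathbf 1=(1,\dots,1)$. If $G(N_{\rm st},z(\theta+t\mathbf 1))>0$ over $v_{\theta+t\mathbf1}$ for some $t\ge0$, take $y_j=Y_j$ with weights zero. So assume this never happens.

Let $\Psi(\theta)$ be the supremum of $H$ over $v_\theta$, with $z=z(\theta)$. Fix $\epsilon$ so small that $\Psi(\theta)>0$. By (4.5), $\Psi$ is bounded above along the ray $\theta+t\mathbf1$.

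Let $\lambda$ be small. Advance along the ray in steps of $\lambda$, until the first pair $\theta'$, $\theta''=\theta'+\lambda\mathbf1$ with $\Psi(\theta'')\le\Psi(\theta')+\kappa\lambda/10$. Then $\Psi(\theta')\ge\Psi(\theta)$. By (2.2), $z(\theta'')\le z(\theta')+\kappa\lambda/10$.

Take a lattice norm over $\theta'$ with $H\ge\Psi(\theta')-\kappa\lambda/10$. For each $i$, apply Step 1 once to every variable of $h$, in an order ending with $h_i$. This gives a norm $N_i$ over $\theta''$ with
$$H(N_i)\ge\Psi(\theta')-\tfrac{2}{10}\kappa\lambda+\kappa\sum\Delta_s\ge\Psi(\theta'')-\tfrac3{10}\kappa\lambda+\kappa\sum\Delta_s,$$
where the $\Delta_s$ belong to the last move. Hence $\Delta_s\le3\lambda/10$ and $G(N_i)\ge\Psi(\theta)-O(\lambda)$.

Let $\sigma$ be the automorphism that multiplies $\pi$ by $\sigma_1$ and acts through the auxiliary grading by $\sigma_2$. Here $\sigma_1,\sigma_2\in k^\times$ are multiplicatively independent. It preserves $H$. By (4.6), the norms $N_i$ and $\sigma N_1$ are within $O(\sqrt\lambda)$ of each other. The implied constants do not depend on $\lambda$.

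*Step 3: $N_i$ has no pole along $h_i$.* Make a general $k$-linear change of $Z_1,\dots,Z_m$. Then $N_i(1\wedge Z_1\wedge\dots\wedge Z_s)=P_s(N_i)$ for all $i$ and $s$.

Fix $i$, and use the notation $N,B,\xi,e$ of the last move. Choose $\lambda'\in\mathbb Z[1/p]$ with $3\lambda/10<\lambda'<\lambda$. Define $B'\supset B$ like $B$, with $\xi_i/\pi^{\lambda'}$ in place of $\xi_i$, enlarging $q$ if necessary.

The coordinates of $1\wedge Z_1\wedge\dots\wedge Z_s$ with respect to $e$ lie in $\pi^{P_s(N)}B$. After division by $\pi^{P_s(N)}$, their least $\theta''$-value is $\Delta_s<\lambda'$. This value must come from a term free of $\xi_i$. So the coordinate vector is a power of $\pi$ times a unimodular vector over $B'$.

Thus the flag $\langle1\rangle\subset\langle1,Z_1\rangle\subset\cdots$ cuts out direct summands of $\bigoplus B'e_l$. A $B'$-basis adapted to it is orthonormal for $N_i$. After rescaling, $N_i$ has an orthogonal basis
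$$1,\qquad Z_s+\sum_{0<l<s}g_{sl}Z_l+g_{s0},\qquad g_{sl}\in B'[1/\pi].$$
The $g_{sl}$ have denominators whose $\theta''$-initial forms do not involve $h_i$. The $v_{N_i}$-values of these basis vectors are the weights of $N_i$, by the formula for $P_s$.

*Step 4: truncation.* Move $\theta''$ to a very close $\theta^*$ whose entries, together with $1$, are $\mathbb Q$-linearly independent. Keep the bases of Step 3 and their values. The estimates of Step 2 on distances and on $G$ persist.

Every element of $C(h)$ now has an expansion in Laurent monomials in $\pi^{1/q}$ and $h$, for some $q$, with finitely many terms below any given value. The expansions of the $g_{sl}$ belonging to $N_i$ contain no negative power of $h_i$.

Apply Lemma 4.1 to the $N_i$ and $\sigma N_1$, with $N=N_1$ and $\beta=0$. Take for $\psi_l$ the sum of the terms of $\psi_l^{N}$ of value less than $\rho-N^\flat(y_l)$. By (4.3), this finite sum is the same for every norm in the set.

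By induction on $s$, comparison with $N_i$ shows that $y_s$ contains no negative power of $h_i$. Comparison with $\sigma N_1$ shows that $\sigma$ acts on $y_s$ by the same scalar as on $Z_s$. So $y_s$ is a homogeneous polynomial, and it does not involve $\pi$.

The norm $N^\flat$ is within $O(\sqrt\lambda)$ of $N_1$. The numbers $v_{N^\flat}(y_s)$ are within $O(\sqrt\lambda)$ of the weights of $N_1$. Move all weights slightly back into $\mathbb Z[1/p]$ and apply (4.5). We obtain weights $\tilde\theta$ on $(h,y_j)$ with
$$\Phi_{j-1}(v_{\tilde\theta},z(\tilde\theta))\ge\Psi(\theta)-O(\sqrt\lambda)>0 .$$
This completes the induction. ∎

## 6. Rigidity

**Proposition 6.1.** *Let $J\subset k[[u]][Y]$ be a finite set whose degree one parts are semistable. Assume one of the following:*

(i) *all terms of $J$ have degree at most $1$;*

(ii) *all terms of $J$ have degree in $[1,1+\eta]$.*

*Let $v'$ be a chart at a $k$-point of $\{u=0\}$, with $v'(J)\ge1$ and $\|w'\|\le\mu$. Then $v'$ has weights $w$ in coordinates $u$, $Y_j-\phi_j$, where $\phi_j$ has entries in $k[[u]][Y_{j+1},\dots,Y_r]$ of degree less than $\omega_j$.*

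*In case* (ii), *the point is the origin and $v'$ is the chart $((u,Y),w)$.*

*Proof.* Choose any coordinates $u$ and an integer $\nu$. Let $J^{[\nu]}$ consist of the truncations of $J$ modulo $(u)^\nu$, together with all monomials of degree at most $1+\eta$ whose total exponent in $u$ is $\nu$. We claim that for $J^{[\nu]}$,
$$\Phi_r(v_\theta,z(\theta))\le0\quad\text{for all }\theta>0. \tag{6.1}$$

Let $D$ be a common denominator of $w$. In each truncated element, multiply the part of degree $a$ by $u_0^{D|a-1|}$. The resulting set is homogeneous for the grading $Dw$, with $u_0$ of degree $1$ in case (i) and $-1$ in case (ii). Over $k(u_0)$ it differs from $J^{[\nu]}$ only by rescaling the elements and the variables $Y$.

If (6.1) fails, then $\Phi_r>0$ for the new set when $u_0$ has weight zero, and hence when $u_0$ has small positive weight. Apply Proposition 5.1 and set $u_0=0$. This destabilizes the degree one parts of $J$, a contradiction. So (6.1) holds.

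Apply Lemma 3.2 to $v'$. Suppose $\|\delta\|_w<\mu$. Increase all weights slightly to make them positive, and truncate the block-linear coordinates to polynomials. For large $\nu$ this gives a tower contradicting (6.1).

Hence $\|\delta\|_w=\|w'\|=\mu$ for every $v'$ as in the statement. By Lemma 2.1(a), $w'$ is rational, so it equals $w$ up to order. By Lemma 3.2, $v'$ is block-linear with weight $\omega_j$ on the $j$-th block. We may therefore drop the matrices $A_j$. Working upwards from $j=r$, expand $\phi_j$ in the lower coordinates of $v'$, and drop the terms of value at least $\omega_j$. This proves the first assertion.

In case (ii), suppose some $\phi_j\ne0$, and take the largest such $j$. The chart $((u,Y),w)$ and the chart $v'$ both give $J$ value at least $1$. They agree on the blocks below $Y_j$.

Give $u$ small positive rational weights $\theta$, and truncate in $u$ to high order. By (E1) we may clear denominators in all weights. Over the common valuation of $L_j$, the two charts give lattice norms $N,N'$ with bases $(1,Z)$ and $(1,Z-\phi_j)$. They satisfy $N(1)=N'(1)=0$ and $G(N),G(N')\ge-O(\theta)$.

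Write $\phi_j=(f_1,\dots,f_m)$, where $f_1$ has the least value $\rho$. The difference $\omega_j-\rho$ is bounded below by a positive number as $\theta\to0$. A common orthogonal basis of $N$ and $N'$ is
$$Z_1,\qquad Z_1-f_1,\qquad Z_i-(f_i/f_1)Z_1\quad(i>1).$$
It gives $N_t(1)=\min(t,1-t)(\omega_j-\rho)$. By (4.4), $G(N_{1/p})>0$ for small $\theta$. This contradicts (6.1). ∎

**Corollary 6.2.** *Suppose all weights $w_i$ are positive. A finite set of degree one forms over $k[[t]]$ that is semistable at $t=0$ is semistable over $\overline{k((t))}$.*

*Proof.* Destabilizing coordinates would be defined over a finite extension, which we may again call $k((t))$. They form a tower of positive value. Give $t$ a small positive weight, and truncate in $t$ as above. Apply Proposition 5.1 with $u_0=t$, and set $t=0$. This contradicts semistability. ∎

## 7. Semicontinuity and uniqueness

**Proposition 7.1.** *An $\mathfrak m$-primary ideal $I$ has only one locally optimal chart.*

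*Proof.* We begin with a local statement, valid for any ideal.

(∗) *Let $v$ be locally optimal, with positive weights. If $v'$ is admissible, $\|w'\|\le\|w\|$ and $v'\ge v/(1+\eta)$, then $v'=v$.*

Indeed, terms of degree greater than $1+\eta$ have $v'$-value at least $1$. Delete them from the generators and apply Proposition 6.1(ii).

Now let $\mathfrak m^\nu\subset I$. For $s\in[1/\nu,1]$, consider the *$s$-problem*: minimize $\|w\|$ subject to $v(I)\ge1$ and all $w_i\ge s$. For rational $s$ this is, after scaling, the problem for an ideal $I^a+\mathfrak m^{a/s}$. All relevant weights lie in $[1/\nu,2]$, so (∗) applies with a uniform $\eta$.

For fixed coordinates $x$, the $s$-problem has a unique solution $w_x(s)$, because the norm is not constant on any segment of rational direction. Write $v_x(s)$ for the corresponding chart. By parametric linear programming, $w_x$ is continuous and piecewise affine over $\mathbb Q$. Only finitely many functions $w_x$ occur.

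The chart $v_{x,w}$ is monomial in $x'$, with the same weights, exactly when $v_{x,w}(x'_i)\ge w_i$ for all $i$. In our range of weights this is one of finitely many closed rational polyhedral conditions on $w$.

So we can divide $[1/\nu,1]$ into finitely many rational points and open intervals, on each of which the following statements have constant truth value for all $x,x'$:

- $v_x(s)$ is monomial in $x'$;
- $v_x(s)=v_{x'}(s)$;
- $v_x(s)$ is locally optimal.

At $s=1$ the only local optimum is the $\mathfrak m$-adic order. We propagate uniqueness downwards across each interval $(s_0,s_1)$.

Suppose uniqueness holds at $s_1$. Let $v_x(s)$ be locally optimal on the interval. Then $v_x(s_1)$ is locally optimal. Otherwise, by convexity, there would be better charts arbitrarily close to it. These are admissible for $s<s_1$, and contradict (∗) for $s$ near $s_1$. So any two local optima on the interval have the same limit at $s_1$. By (∗) they coincide.

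Suppose uniqueness holds on the interval, and let $v$ be locally optimal at $s_0$. Among the $x$ in which $v$ is monomial, choose one minimizing $\|w_x(s)\|$ for a given $s$ in the interval. If $v_x(s)$ is monomial in $x'$, then so is its limit $v$. Hence $v_x(s)$ is locally optimal. So $v$ is the limit of the unique local optimum on the interval.

At $s=1/\nu$ we obtain the proposition. ∎

**Proposition 7.2.** *Let $I\subset k[[t]][[x]]$, with at most $n$ variables $x$. Let $I_0$ be its specialization at $t=0$, and $I_{\rm gen}$ its extension to $\overline{k((t))}[[x]]$. Then $\mu(I_0)\le\mu(I_{\rm gen})$.*

*Proof.* If $I\not\subset(x)$, then $I_{\rm gen}$ is the unit ideal. So by Lemma 2.1(d) it suffices to treat ideals with $(x)^\nu\subset I\subset(x)$ for some $\nu$. By Lemma 2.1(c), we may choose a counterexample of this kind with $\mu(I_0)$ maximal. Let $w$ be optimal weights for $I_0$. They are positive.

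Consider coordinate systems $y$ generating $(x)$, over the integer rings of finite extensions of $k((t))$. Expand generators of $I$ as $f_l=\sum f_{l\alpha}y^\alpha$, and put
$$\epsilon(y)=\min_{l,\ \langle w,\alpha\rangle<1}\ \frac{\operatorname{ord}_tf_{l\alpha}}{1-\langle w,\alpha\rangle}.$$
This depends on a finite jet of $y$. These jets form an affinoid space, on which the $f_{l\alpha}$ are regular functions.

The function $\epsilon$ attains its supremum. If the $f_{l\alpha}$ concerned have a common zero, this is clear. Otherwise apply the maximum modulus principle [BGR, §6.2.1] to $1/f_{l\alpha}$ on the rational domain where the index $(l,\alpha)$ gives the minimum.

Choose a maximizing $y$, extending $k((t))$ if necessary. We have $\epsilon=\epsilon(y)>0$, because optimal coordinates for $I_0$ can be lifted. So $(y,w)$ reduces to an optimal chart of $I_0$, and the degree one parts of the $f_l$ are semistable at $t=0$.

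If $\epsilon=\infty$, then $(y,w)$ is admissible for $I_{\rm gen}$. It is locally optimal by Corollary 6.2, and hence optimal by Proposition 7.1. So $I$ is not a counterexample.

If $\epsilon<\infty$, extend $k((t))$ again, and let $I'$ be generated by the series $t^{-\epsilon}f_l(t^{\epsilon w}y')$. These are integral. Their reductions are polynomials of degree at most $1$, with the same semistable degree one parts. Proposition 6.1(i) gives $\mu(I'_0)\ge\mu(I_0)$.

If equality held, then $w$ would be admissible for $I'_0$ in coordinates $y'_i-\sum\phi_{i\alpha}y'^\alpha$, with $0<\langle w,\alpha\rangle<w_i$. The coordinates
$$y_i-\sum\phi_{i\alpha}t^{\epsilon(w_i-\langle w,\alpha\rangle)}y^\alpha$$
would then have larger $\epsilon$ than $y$.

So $\mu(I_0')>\mu(I_0)$. But $I'+(y')^\nu$ has generic fibre isomorphic to that of $I$. It is therefore a counterexample with larger special value, contrary to our choice. ∎

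**Proposition 7.3.** *Every nonzero ideal $I\subset\mathfrak m$ has a unique optimal chart.*

*Proof.* Let $v$ and $v'$ be optimal. For an integer $a\ge1$, put $F=\{v'\ge a\}$. Scaling by the weights of $v$ degenerates $F$ to the ideal $F_0$ of its $v$-initial forms. By Proposition 7.2, $\mu(F_0)\le\mu(F)\le\mu(I)/a$. So some chart $v''$ of norm at most $\mu(I)$ has $v''(F_0)\ge a$.

Let $J_1$ be the degree one parts, for $v$, of generators of $I$. Since $I^a\subset F$, we get $v''(J_1)\ge1$. Proposition 6.1(ii) gives $v''=v$. Thus $v(F)\ge a$ for every $a$. Applying this to powers of elements gives $v\ge v'$. By symmetry $v=v'$. ∎

## 8. The algorithm

A *weighted centre* on a smooth scheme $U$ is a filtration of $\mathcal O_U$ which, étale locally along its support, has the form $F^a=(x^\alpha:\langle w,\alpha\rangle\ge a)$ with $w$ rational. Let $D$ be the least common denominator of $w$.

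The *weighted blow-up* is the stack-theoretic Proj of $\bigoplus_{i\ge0}F^{i/D}$. Locally it is $[B_+/\mathbb G_m]$, where
$$B=\operatorname{Spec}\mathcal O_U[s,x_i']/(x_i-s^{Dw_i}x_i'),\qquad B_+=B\setminus\{x'=0\},$$
and $i$ runs over the indices with $w_i>0$. It is smooth, and proper and birational over $U$. If $I\subset F^1$, the *transform* of $I$ is $s^{-D}I$.

For a closed point $Q$, write $\mu_Q(I)$ for the invariant of $I\widehat{\mathcal O}_{U,Q}$.

**Proposition 8.1.** *Let $U$ be smooth of finite type over $k$, of dimension less than $n$. Let $I\ne\mathcal O_U$ be an ideal that is nonzero on every component.*

*Then $\mu_Q(I)$ attains a minimum $\mu$. There is a unique weighted centre, supported on the minimum locus, that induces the optimal chart at each closed point of this locus. On its weighted blow-up, the transform of $I$ has invariant greater than $\mu$ everywhere.*

*Proof.* The function $Q\mapsto\mu_Q(I+\mathfrak m_Q^\nu)$ is constructible. Its sublevel sets are closed, by Proposition 7.2 applied to Taylor expansions along arcs. By Lemma 2.1(d), the sublevel sets of $\mu_Q(I)$ are closed as well. Since $U$ is Noetherian, the minimum is attained.

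Let $Q$ be a point of the minimum locus, with optimal weights $w$. Admissibility is expressed by finitely many equations $f_l=\sum g_{l\alpha}x^\alpha$ in the unknowns $g_{l\alpha}$ and $x$. By Artin approximation [Ar], there is an étale neighbourhood of $Q$ with coordinates $x$ such that $I\subset F^1$. This chart has norm $\mu$, so it is optimal at every closed point of its support.

Let $Q'\in B_+$ be a closed point over $Q$. Restrict the transform of $I$ to $\{s=0\}$ and complete at $Q'$. The result is generated by the semistable degree one parts of $I$. The point $Q'$ lies in $\{u=0\}$ and is not the origin. So Proposition 6.1(ii) and Lemma 2.1(e) show that the transform has invariant greater than $\mu$ at $Q'$.

The locus in $B_+$ where the invariant is at most $\mu$ is closed and $\mathbb G_m$-stable. By properness, its image in the neighbourhood is closed. This image misses $Q$, so after shrinking the locus is empty.

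In particular the invariant exceeds $\mu$ off the support of $F$. So this support is exactly the minimum locus. By Proposition 7.3 the local filtrations agree on overlaps, and they descend to $U$. ∎

### Proof of Theorem 2

Take $n=3d$. First suppose that the ground field is $k$.

Every stack obtained from $W$ by weighted blow-ups has the form $[V/\mathbb T]$, with $V$ smooth and $\mathbb T$ a torus. It has finite inertia, and its stabilizers are generically trivial.

Such a stack has a smooth atlas of dimension at most $2d$. Indeed, the stabilizer $\Gamma$ of a closed point acts faithfully on the normal space to its orbit, so $\dim\operatorname{Lie}\Gamma\le d$. Take a smooth subvariety through the point whose tangent space is complementary to the image of $\operatorname{Lie}\mathbb T$. It is smooth over $[V/\mathbb T]$ near the point, and has dimension at most $d+\dim\operatorname{Lie}\Gamma$.

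The fibre product of two such atlases has dimension at most $3d$. By Lemma 2.1(e) and Proposition 7.3, the invariant and the centre of Proposition 8.1 descend to the stack. For the same reason they commute with smooth surjections.

(1) Blow up the canonical centre, replace $I$ by its transform, and repeat. The minimum of $\mu$ increases strictly at each step. By Lemma 2.1(c) we reach the unit ideal. The pullback of $I$ is then a product of invertible ideals.

(2) Let $X$ have codimension $e$. At its smooth points the invariant is $\mu_e=\|(1,\dots,1,0,\dots)\|$, with $e$ ones.

At a singular point the ideal lies in $(x_1,\dots,x_{e'})+\mathfrak m^2$ for some $e'<e$. So the weights $(1,\dots,1,\frac12,\dots,\frac12)$, with $e'$ ones, are admissible. By (2.2) their norm is less than $\mu_e$.

Hence, as long as $X$ is singular, the canonical centre lies in its singular locus. The ideal of the strict transform contains the transform of the ideal, so the minimum of $\mu$ again increases strictly. After finitely many steps the strict transform $\mathcal X$ is smooth.

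Over a general perfect field $k_0$, extend scalars to an uncountable algebraically closed field $k$. By uniqueness, each centre is invariant under $\operatorname{Aut}(k/k_0)$. The fixed field of this group is $k_0$, so the centres are defined over $k_0$.

(3) We use Bergh's destackification theorem [Be, Theorem 1.2]. It applies to a smooth stack of finite type with finite inertia and diagonalizable stabilizers. It gives a sequence of blow-ups in smooth centres and root stacks along smooth divisors, after which the coarse space is smooth. Starting with empty boundary, it does not modify the open set where the stack is already a scheme.

Apply it to $\mathcal X$. Every operation we have used induces a projective morphism on coarse spaces. So the final coarse space is the required resolution. ∎

### Proof of Theorem 1

By Chow's lemma and passage to a closure, we may assume that $X$ is projective. Since the ground field is perfect, $X$ is birational to a hypersurface in $\mathbb P^{\dim X+1}$. Theorem 2(3) gives a smooth projective variety $X_1$ birational to $X$.

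Apply Theorem 2(1) to the base ideal of $X_1\dashrightarrow X$. This gives a smooth proper stack with a birational morphism to $X$. Destackify it. The morphism factors through the resulting smooth projective coarse space, which is the required resolution. ∎
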